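\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}

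\title{\bf The Maximum of the Non--Hermitian Characteristic Polynomial up to Tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an $N\times N$ matrix with real or complex i.i.d.\ entries of mean zero and variance $1/N$, with all moments finite. We prove that the maximum of $\log|\det(X-z)|+\frac N2(1-|z|^2)$ over a region in the bulk of the spectrum equals $\frac1{\sqrt2}(\log N-\frac34\log\log N)$ up to a tight error. This is the non-Hermitian analog of the Fyodorov--Hiary--Keating conjecture, up to tightness. The leading term was found by Cipolloni and Landon \cite{CLmax}.

The proof builds on the dynamical short-scale local laws of \cite{CLdeloc}. We extend them to pairs of resolvents and to the scale $1/N$, and show that they remain valid at the random points where the determinant is largest.
\end{abstract}

\section{Introduction}

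The logarithm of the characteristic polynomial of a large random matrix resembles a logarithmically correlated Gaussian field. For fields that are exactly Gaussian the maximum is well understood. If $\varphi$ is a centered Gaussian field on an $n\times n$ box of $\mathbb Z^2$ with covariance $\log n-\log_+|v-v'|+O(1)$, then by \cite{DRZ}
\begin{equation}\label{eq:bn}
\max\varphi=b_n+O_{\PP}(1),\qquad b_n:=2\log n-\tfrac34\log\log n .
\end{equation}
The first term would be the same for independent variables. It is the coefficient $\frac34$ that reflects the logarithmic correlations.

Fyodorov, Hiary and Keating \cite{FHK} predicted an expansion of this kind for Haar unitary matrices. For the circular ensembles the first two terms, tightness, and convergence in law were established in \cite{ABB,PZ1,CMN,PZ2}. For Wigner matrices the leading term is due to Bourgade, Lopatto and Zeitouni \cite{BLZ}, who also compared Gaussian divisible matrices with the GOE up to a tight error. Second order asymptotics for random Jacobi matrices appear in \cite{AZ}.

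For non-Hermitian matrices the field is two-dimensional and is related to the Gaussian free field \cite{RV}. Lambert \cite{Lam} showed that for the complex Ginibre ensemble the maximum is $(1+o(1))\log N/\sqrt2$; see \cite{LLZ} for Coulomb gases. The work closest to ours is \cite{CLmax}, where Cipolloni and Landon obtained this leading term for real and complex i.i.d.\ matrices.

We prove that for such matrices, and for any compact subset $\Omega$ of the open unit disc with non-empty interior,
\begin{equation}\label{eq:intro}
\max_{z\in\Omega}\Big(\log|\det(X-z)|+\frac N2(1-|z|^2)\Big)=\frac1{\sqrt2}\Big(\log N-\frac34\log\log N\Big)+O_{\PP}(1).
\end{equation}
We point out three features of this result.
\begin{enumerate}[label=(\roman*)]
\item The error $o(\log N)$ of \cite{CLmax} is replaced by the exact second order term and a tight remainder.
\item The entries need not have a density or a Gaussian component, and their third and fourth moments are arbitrary. Random sign matrices are included.
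\item Real matrices are covered, and $\Omega$ may meet the real axis. To our knowledge the second order term was not known even for the real Ginibre ensemble.
\end{enumerate}
A related line of work concerns the convergence of powers of $|\det(X-z)|$ to Gaussian multiplicative chaos. We refer to \cite{CLgmc} and, for the critical chaos with complex entries, to \cite{CFG}. We do not use these results.

\subsection{Methodology}

We start from an idea that Cipolloni and Landon \cite{CLdeloc} used to prove optimal eigenvector delocalization. They evolve the traces of the resolvent $G$ of the Hermitization and of $G^2$ together, along a single characteristic of a matrix Brownian flow (compare \cite{HL,Bou}). This system closes, its martingale terms have Gaussian tails, and the errors in the initial data are forgotten. The outcome is a local law without polynomial losses for $N\eta\ge C\log N$.

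Along a characteristic the log-determinant is close to a martingale, and its covariation at two points is a trace of two resolvents; see \cite{CLmax,BCH}. We compare a softmax of this field with that of a Gaussian field, by the interpolation familiar from the Sudakov--Fernique inequality \cite{Cha}. To make the total error $O(1)$ we must reach $N\eta\asymp1$, and this raises three difficulties.

First, on these scales the local law cannot be expected to hold at all points at once. However, the interpolation only needs it at points drawn from the Gibbs measure of the field. Because the past is forgotten, a first failure at scale $k=N\eta$ has \emph{conditional} probability at most $Ce^{-ck^{1/6}}$. From that scale onwards a Gibbs weight grows by at most a power of $k$ in mean square. The failures therefore carry little Gibbs mass (Lemma~\ref{lem:gibbs}).

Second, this argument needs deterministic bounds on the drift and the quadratic variation of the field, also where the local law fails. We obtain them by regularizing the determinant through a variational formula (Lemma~\ref{lem:U}). This is a modified Hopf--Lax formula for the Hamilton--Jacobi equation of the regularized determinant, an equation of the type studied in \cite{BGNTW,DHK}.

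Third, traces of two resolvents satisfy a Riccati equation, as in \cite{CES}. This equation has one direction in which errors are not forgotten, and a direct estimate loses a factor $\log N$. We parametrize that direction by the squared distance between the two resolvents. The noise then vanishes with the distance, and the loss disappears (Lemma~\ref{lem:contract}).

\subsection{Notations and conventions}

For matrices of size $N$ or $2N$ we set $\tr M:=N^{-1}\Tr M$ and $\|M\|_2^2:=\tr MM^*$. The operator norm is $\|M\|$ and the transpose is $M^{\mathfrak t}$. The projections onto the first and last $N$ coordinates of $\mathbb C^{2N}$ are $E_1$ and $E_2$. For a function $f$ of several real variables, $\|\nabla^jf\|_1$ is the sum of the absolute values of its partial derivatives of order $j$.

For a finite set $\cZ$, a vector $\bx\in\mathbb R^{\cZ}$ and $\lambda\ge1$, the softmax and the Gibbs weights are
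\[
\cM_\lambda(\bx):=\frac1\lambda\log\sum_{z\in\cZ}e^{\lambda x_z},\qquad p_z(\bx):=\partial_z\cM_\lambda(\bx)=e^{\lambda(x_z-\cM_\lambda(\bx))},
\]
where $\partial_z:=\partial/\partial x_z$. Since $\partial_wp_z=\lambda p_z(\delta_{zw}-p_w)$, we have $\|\nabla^j\cM_\lambda\|_1\le C(j)\lambda^{j-1}$.

We fix $r_0<1$. Unless stated otherwise, points $z,w$ satisfy $|z|,|w|\le r_0$. The constants $c,C$, and those in $\lesssim$, $\asymp$ and $O(\cdot)$, may depend on $r_0$, on a fixed $\lambda$, and on the moment bounds below. They do not depend on the parameter $K$ introduced later unless we write $O_K$. A family of events holds \emph{with overwhelming probability} (w.o.p.) if, for every $D>0$ and all large $N$, each of them has probability at least $1-N^{-D}$. We always assume that $N$ is large.

\section{Main results}

\begin{definition}\label{def:model}
An \emph{i.i.d.\ matrix} is an $N\times N$ matrix whose entries are independent copies of $N^{-1/2}\chi$, where $\E\chi=0$, $\E|\chi|^2=1$, and $\E|\chi|^p\le C_p$ for every $p$, with $C_p$ independent of $N$. Either $\chi$ is real, and we set $\beta=1$, or $\chi$ is complex with $\E\chi^2=0$, and we set $\beta=2$. We write $\Xi$ for the i.i.d.\ matrix with Gaussian entries and the same $\beta$.
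\end{definition}

For an $N\times N$ matrix $Y$ and $\eta\ge0$ let
\[
\Psi_Y(z,\eta):=\frac12\log\det\big((Y-z)(Y-z)^*+\eta^2\big)+\frac N2(1-|z|^2).
\]
Thus $\Psi_X(z,0)$ is the field in \eqref{eq:intro}. We also set
\[
m_N:=\frac1{\sqrt2}\Big(\log N-\frac34\log\log N\Big).
\]

\begin{thm}\label{thm:main}
Let $X$ be a real or complex i.i.d.\ matrix, and let $\Omega$ be a compact subset of $\{|z|<1\}$ with non-empty interior. Then
\[
\lim_{y\to\infty}\limsup_{N\to\infty}\PP\Big(\Big|\max_{z\in\Omega}\Psi_X(z,0)-m_N\Big|\ge y\Big)=0 .
\]
\end{thm}

The theorem determines every diverging term in the expansion of the maximum. We do not prove that the remainder converges in law, and we do not treat the edge $|z|=1$.

\begin{rem}[Real matrices]
For $\beta=1$ the Gaussian field that we compare with is not homogeneous. Near the real axis its variance doubles and its mean becomes negative of order $\log N$; see \eqref{eq:Gamma}. Lemma~\ref{lem:gauss} shows that this region does not change the centering $m_N$.
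\end{rem}

\section{Proof of Theorem~\ref{thm:main} by characteristics}

\subsection{Hermitization and the flow}

Given $Y$, $z$ and $\eta>0$, put $A:=Y-z$, $R:=(AA^*+\eta^2)^{-1}$ and
\[
H:=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad G:=(H-\ii\eta)^{-1}=\begin{pmatrix}\ii J&F\\F^*&\ii\widetilde J\end{pmatrix}.
\]
Here $J=\eta R$, $\widetilde J=\eta(A^*A+\eta^2)^{-1}$ and $F=RA$. With $g:=\tr J=\tr\widetilde J$ we have
\begin{equation}\label{eq:ward}
\tr J^2+\tr FF^*=\tr R=\frac g\eta=\frac12\|G\|_2^2 .
\end{equation}

We use one known estimate on the resolvent. It follows from the entrywise local law, see \cite[Theorem 5.2]{AEK21} and \cite{AEK18}. Suppose that $Y$ has independent entries, not necessarily with the same law, each as in Definition~\ref{def:model}. Then for fixed $r_1<1$ and $\delta>0$, uniformly in $|z|\le r_1$ and $N^{-1+\delta}\le\eta\le1$,
\begin{equation}\label{eq:ll}
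\max_{i,j}|G_{ij}|\le C(r_1)\qquad\text{w.o.p.}
\end{equation}

Fix $\xi:=10^{-3}$, $T:=N^{-\xi}$ and $t_0:=1-T$. Let $W$ be an i.i.d.\ matrix. Let $B_t$ be an independent matrix of standard real ($\beta=1$) or complex ($\beta=2$) Brownian motions. We study the flow
\begin{equation}\label{eq:flow}
Y_t:=\sqrt{t_0}\,W+N^{-1/2}(B_t-B_{t_0}),\qquad t\ge t_0 .
\end{equation}
Throughout we write
\[
\tau:=1-t,\qquad k:=N\tau,\qquad t_K:=1-K/N\quad(K\ge1),\qquad \rho_z:=\sqrt{1-|z|^2},
\]
and we only consider times with $k\ge1$. The It\^o rule for the Hermitization of $Y_t$ is $\dd H\,M\,\dd H=(\cS[M]+\cT[M])\dd t$, where
\begin{equation}\label{eq:ito}
\cS[M]:=\tr(E_2M)E_1+\tr(E_1M)E_2,\qquad \cT[M]:=\frac{\one_{\beta=1}}N\big(E_1M^{\mathfrak t}E_2+E_2M^{\mathfrak t}E_1\big).
\end{equation}

Our regularized field is
\begin{equation}\label{eq:U}
U_t(z):=\max_{\eta>0}\Lambda_t(z,\eta),\qquad \Lambda_t(z,\eta):=\Psi_{Y_t}(z,\eta)+\log\frac\eta\tau-\frac{N\eta^2}{2\tau}.
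\end{equation}
The function $\Lambda$ is strictly concave in $x=\eta^2$. Its maximizer $\hat\eta=\hat\eta_t(z)$ is the unique solution of
\begin{equation}\label{eq:crit}
\tr R+\frac1{N\eta^2}=\frac1\tau .
\end{equation}
We write $\hat F_z$ for $F$ evaluated at $\hat\eta$.

\begin{lem}\label{lem:U}
We have
\[
\dd U_t(z)=N^{-1/2}\Re\Tr(\hat F_z^*\dd B_t)+\Big(e_t(z)-\frac{\one_{\beta=1}}2\Re\tr\hat F_z\hat F_{\bar z}^*\Big)\dd t,\qquad 0\le e_t(z)\le\frac3{2N\hat\eta^2},
\]
and
\[
\dd[U(z),U(w)]_t=\frac12\Re\big(\tr\hat F_z\hat F_w^*+\one_{\beta=1}\tr\hat F_z\hat F_{\bar w}^*\big)\dd t .
\]
All drifts and covariation rates are deterministically bounded by $2/\tau$ in absolute value.
\end{lem}

\begin{proof}
For fixed $\eta$, It\^o's formula and \eqref{eq:ito} give
\begin{align*}
\dd\Psi&=\tfrac12\Tr(G\,\dd H)-\tfrac14\Tr(G\,\dd H\,G\,\dd H)\\
&=N^{-1/2}\Re\Tr(F^*\dd B)+\Big(\frac N2g^2-\frac{\one_{\beta=1}}2\Re\tr FF^{\mathfrak t}\Big)\dd t .
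\end{align*}
If $\beta=1$, then $\hat\eta(\bar z)=\hat\eta(z)$ and $\hat F_z^{\mathfrak t}=\hat F_{\bar z}^*$.

By the implicit function theorem $U$ is a smooth function of $(t,Y)$. Its first derivatives are those of $\Lambda$ at $x=\hat\eta^2$. Its Hessian in $Y$ is $\nabla^2\Lambda+(\nabla\partial_x\Lambda)^{\otimes2}/|\partial_x^2\Lambda|$. By \eqref{eq:crit},
\[
\frac N2g^2+\partial_t\Lambda=\frac{Nx}2\Big(\frac1\tau-\frac1{Nx}\Big)^2+\frac1\tau-\frac{Nx}{2\tau^2}=\frac1{2Nx}.
\]
Since $\partial_xF=-R^2A$, the quadratic variation rate of $\partial_x\Lambda$ at fixed $x$ is at most $\tr R^4AA^*\le x^{-1}\tr R^2$. Moreover $|\partial_x^2\Lambda|\ge\frac N2\tr R^2$. The rank one part of the Hessian therefore adds a drift in $[0,(Nx)^{-1}]$. This proves the first formula, and the second follows from it. Finally, \eqref{eq:ward} and \eqref{eq:crit} give $\|\hat F_z\|_2^2\le1/\tau$ and $(N\hat\eta^2)^{-1}\le1/\tau$.
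\end{proof}

\subsection{Gaussian comparison on short scales}

Define
\begin{equation}\label{eq:kappa}
\kappa_t(z,w):=\frac{\rho_z\rho_w}{\Delta},\qquad \Delta:=t|z-w|^2+\tau^2+t\tau(\rho_z^2+\rho_w^2)\asymp\tau+|z-w|^2 .
\end{equation}
The formula $\Delta^{-1}=\int_0^\infty e^{-s\Delta}\dd s$ shows that $\kappa_t$ is positive semidefinite. Also $\kappa_t(\bar z,\bar w)=\kappa_t(z,w)$. Hence there is a Gaussian process $\Gamma_t(z)$ with $\Gamma_0=0$ and independent increments in $t$, whose drift and covariance rate are
\begin{equation}\label{eq:Gamma}
-\frac{\one_{\beta=1}}2\kappa_t(z,\bar z)\qquad\text{and}\qquad\frac12\big(\kappa_t(z,w)+\one_{\beta=1}\kappa_t(z,\bar w)\big).
\end{equation}

The next proposition is the main technical result of the paper. It is proved in Section~\ref{sec:prop}.

\begin{prop}\label{prop:main}
Fix $\lambda\ge1$ and $K\ge1$. Let $\cZ\subset\{|z|\le r_0\}$ be a deterministic set of at most $N^2$ points, and regard $U_t$ and $\Gamma_t$ as vectors in $\mathbb R^{\cZ}$. Then
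\begin{equation}\label{eq:propa}
\E\sum_{z\in\cZ}p_z(U_{t_K})\one\{\hat\eta_{t_K}(z)>2K/N\}\le\frac CK .
\end{equation}
Moreover, for all $m\in\mathbb R$ and $y\ge1$,
\begin{equation}\label{eq:propb}
\PP\big(|\cM_\lambda(U_{t_K})-m|\ge2y\big)\le\PP\big(|\cM_\lambda(\Gamma_{t_K})-m|\ge y\big)+\frac Cy+\frac CN .
\end{equation}
\end{prop}

We need four further lemmas, whose proofs are in the appendices. For $\Omega$ as in Theorem~\ref{thm:main} let
\[
\cG_\Omega:=\Omega\cap(20\sqrt N)^{-1}(\mathbb Z+\ii\mathbb Z).
\]

\begin{lem}\label{lem:gauss}
Fix $\lambda\ge8$ and $K\ge1$. Let $\cZ=s_N\cG_\Omega$, where $s_N\le1$ and $s_N\to1$. Then $\cM_\lambda(\Gamma_{t_K})-m_N$ is tight.
\end{lem}

\begin{lem}\label{lem:last}
For $K\ge4$ there is $y=y(K)$ with the following property. If $A\in\mathbb C^{N\times N}$ and $0<\eta\le2K/N$ are deterministic and $\tr(AA^*+\eta^2)^{-1}\le N/K$, then
\[
\PP\Big(\log|\det(A+N^{-1/2}\Xi)|\le\tfrac12\log\det(AA^*+\eta^2)-y\Big)\le\frac{17}K .
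\]
\end{lem}

\begin{lem}\label{lem:four}
Fix $K\ge1$ and $\delta:=\xi/40$. Given an i.i.d.\ matrix $X$, one can choose $W$, with moment bounds $3^pC_p$, so that $\widetilde X:=t_K^{-1/2}Y_{t_K}$ has the following property. Let $\ell_Y(z)=c_1\Psi_Y(z,\eta_1)+c_2\Psi_Y(z,\eta_2)$, with $|c_j|\le2N^\delta$ and $N^{-1-\delta}\le\eta_j\le N^{-1}$. Then, uniformly in $m\in\mathbb R$,
\[
\PP\big(\max_{\cG_\Omega}\ell_X\ge m+1\big)\le\PP\big(\max_{\cG_\Omega}\ell_{\widetilde X}\ge m\big)+o(1).
\]
The same holds with $X$ and $\widetilde X$ exchanged.
\end{lem}

\begin{lem}\label{lem:grid}
Let $\Omega'\subset\{|z|<1\}$ be a closed disc containing $\Omega$ in its interior. With probability $1-o(1)$,
\[
\max_{z\in\Omega}\Psi_X(z,0)\le\max\Big\{0,\ \log2+\max_{z\in\cG_{\Omega'}}\Psi_X(z,0)\Big\}.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $r_0$ so that $\Omega\subset\{|z|\le r_0\}$, and fix a large $K$. Take $W$ and $\widetilde X$ from Lemma~\ref{lem:four}, and let $\cG:=\cG_\Omega$ and $\cZ:=\sqrt{t_K}\,\cG$. By scaling,
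\begin{equation}\label{eq:scale}
\Psi_{\widetilde X}(z,\eta)=\Psi_{Y_{t_K}}(\sqrt{t_K}z,\sqrt{t_K}\eta)+O(K).
\end{equation}

\emph{Step 1: the matrix $\widetilde X$.} We claim that there is $y=y(K)$ such that, with probability at least $1-C/K$,
\begin{equation}\label{eq:tilde}
\max_{\cG}\Psi_{\widetilde X}(\cdot,0)\ge m_N-y,\qquad\max_{\cG}\Psi_{\widetilde X}(\cdot,N^{-1})\le m_N+y .
\end{equation}
By \eqref{eq:propb} and Lemma~\ref{lem:gauss}, there is $y_1=y_1(K)\ge1$ such that, with probability at least $1-1/K$,
\[
|\cM_\lambda(U_t)-m_N|\le y_1\qquad\text{for }\lambda\in\{8,16\}\text{ and }t\in\{t_K,t_{K+1}\}.
\]
Taking $\eta=\tau$ in \eqref{eq:U} gives $\Psi_{Y_{t_K}}(z,K/N)\le U_{t_K}(z)+K/2$. Since $\Psi$ increases with $\eta$, the second bound in \eqref{eq:tilde} follows from \eqref{eq:scale}.

For the first bound, consider the Gibbs weights of $U:=U_{t_{K+1}}$ with $\lambda=16$. The set $\{z:U(z)\le m_N-4y_1\}$ has mass at most
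\[
\exp\big(8(m_N-4y_1)+8\cM_8(U)-16\cM_{16}(U)\big)\le e^{-8y_1}<\tfrac12 .
\]
By \eqref{eq:propa}, with probability at least $1-C/K$ the set where $\hat\eta>2(K+1)/N$ has mass at most $\frac12$. We can then choose a point $z_*\in\cZ$ outside both sets, as a function of $Y_{t_{K+1}}$. By \eqref{eq:U},
\[
\Psi_{Y_{t_{K+1}}}(z_*,\hat\eta)\ge U(z_*)-\log2\ge m_N-4y_1-\log2 .
\]
The increment $Y_{t_K}-Y_{t_{K+1}}$ is independent of the past and has the law of $N^{-1/2}\Xi$. By \eqref{eq:crit}, Lemma~\ref{lem:last} applies conditionally to $A=Y_{t_{K+1}}-z_*$, with $K+1$ in place of $K$. Together with \eqref{eq:scale} this proves \eqref{eq:tilde}.

\emph{Step 2: the matrix $X$.} Let $\eta_*:=N^{-1-\delta}$. Denote the singular values of $Y-z$ by $a_i$, put $\nu_i:=\eta_*^2/(a_i^2+\eta_*^2)$, and define
\[
D_Y(z):=\Psi_Y(z,2\eta_*)-\Psi_Y(z,\eta_*)=\frac12\sum_i\log(1+3\nu_i),\qquad\ell_Y(z):=\Psi_Y(z,\eta_*)-N^\delta D_Y(z).
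\]
On the event \eqref{eq:tilde}, the maximizer of $\Psi_{\widetilde X}(\cdot,0)$ on $\cG$ satisfies $\prod_i(1+(Na_i)^{-2})\le e^{4y}$. At this point $D_{\widetilde X}\le\frac32e^{4y}N^{-2\delta}$, and so $\max_{\cG}\ell_{\widetilde X}\ge m_N-y-1$. By Lemma~\ref{lem:four}, with probability at least $1-C/K-o(1)$,
\[
\max_{\cG}\ell_X\ge m_N-y-2,\qquad\max_{\cG}\Psi_X(\cdot,N^{-1})\le m_N+y+2 .
\]
At the maximizer of $\ell_X$ we then have $D_X\le(2y+4)N^{-\delta}$. Hence $\sum_i\nu_i=o(1)$, and
\[
\Psi_X(z,0)=\Psi_X(z,\eta_*)+\frac12\sum_i\log(1-\nu_i)\ge m_N-y-3 .
\]
As $K$ is arbitrary, $\max_{\cG_\Omega}\Psi_X(\cdot,0)-m_N$ is tight. This gives the lower bound of the theorem. The upper bound follows from the same statement for a disc $\Omega'$ and Lemma~\ref{lem:grid}.
\end{proof}

\section{Proof of Proposition~\ref{prop:main}}\label{sec:prop}

The proof has three parts. We first prove a local law at a fixed pair of points. We then transfer it to points drawn from a Gibbs measure, and finally carry out the interpolation.

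Along with \eqref{eq:flow} we consider the \emph{Gaussian flow} $Y_t=N^{-1/2}B_t$, started at $t=0$. Lemma~\ref{lem:U} and all lemmas of this section apply to both flows. The letters $u,v$ denote logarithmic time, so that
\[
u=-\log\tau\le\log N,\qquad\dd u=\dd t/\tau,\qquad k_u=Ne^{-u}.
\]
We write $u_{\rm in}$ for the starting time of the flow and $\cF_u$ for its filtration.

\subsection{Two resolvents along characteristics}

Let $G_z$, $J_z$, $F_z$, $g_z$ be evaluated at $Y_t$ and on the characteristic $\eta=\rho_z\tau$. Put $h_z:=g_z-\rho_z$. For a pair $(z,w)$ let $Q_{ij}:=\tr E_iG_zE_jG_w^*$. Then $Q_{11}$ and $Q_{22}$ are real, and $Q_{12}=\overline{Q_{21}}=\tr F_zF_w^*$. Define
\begin{equation}\label{eq:vars}
\begin{aligned}
s&:=\tau\Big(\Re Q_{12}+\frac{Q_{11}+Q_{22}}2\Big),&r&:=\tau\Big(\Re Q_{12}-\frac{Q_{11}+Q_{22}}2\Big),\\
\zeta&:=\tau\Big(\frac{Q_{11}-Q_{22}}2+\ii\Im Q_{12}\Big),\qquad&\eps&:=\frac\tau4\|G_z-G_w\|_2^2 .
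\end{aligned}
\end{equation}
A subscript $zz$ refers to the pair $(z,z)$. We have $\zeta_{zz}=0$, and by \eqref{eq:ward},
\begin{equation}\label{eq:rel}
s_{zz}=1+h_z/\rho_z,\qquad\eps=\tfrac12(s_{zz}+s_{ww})-s .
\end{equation}

\begin{lem}\label{lem:sde}
Let $\mathfrak e:=|h_z|+|h_w|+k^{-1}$. As long as $g_z,g_w\le2$,
\begin{align*}
\dd h_z&=\big(r_{zz}h_z+O(k^{-1})\big)\dd u+\dd\cN^h,\\
\dd r&=\big(-r+r^2-|\zeta|^2+O(\mathfrak e)\big)\dd u+\dd\cN^r,\\
\dd\zeta&=\big((r-\eps)\zeta+O(\mathfrak e)\big)\dd u+\dd\cN^\zeta,\\
\dd\eps&=\big(\eps-\eps^2+|\zeta|^2+O(\sqrt\eps\,\mathfrak e+\mathfrak e^2)\big)\dd u+\dd\cN^\eps .
\end{align*}
The martingales $\cN^h,\cN^r,\cN^\zeta$ have quadratic variation $O(k^{-2})\dd u$, and $\cN^\eps$ has quadratic variation $O(\eps k^{-2})\dd u$.
\end{lem}

\begin{proof}
We have $\|G_z\|\lesssim\tau^{-1}$, and $\|G_z\|_2\lesssim\tau^{-1/2}$ by \eqref{eq:ward}. In particular the quantities in \eqref{eq:vars} are $O(1)$. The map $\cT$ has norm at most $N^{-1}$ for both $\|\cdot\|$ and $\|\cdot\|_2$. Since $\cS[G_z]=\ii g_z$, It\^o's formula gives
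\begin{equation}\label{eq:dG}
\dd G_z=-G_z\,\dd H\,G_z+\mathcal R_z\dd t,\qquad\mathcal R_z:=\ii h_zG_z^2+G_z\cT[G_z]G_z,\qquad\|\mathcal R_z\|_2\lesssim\mathfrak e\,\tau^{-3/2}.
\end{equation}
The martingale $\tr(M\dd H)$ has quadratic variation $O(N^{-2}\|M\|_2^2)\dd t$. The equation for $h_z$ follows by taking the trace in \eqref{eq:dG}, because
\[
\tr G_z=2\ii g_z,\qquad\tr G_z^2=2r_{zz}/\tau,\qquad|\tr G_z\cT[G_z]G_z|\lesssim(k\tau)^{-1}.
\]

For the other equations we use
\begin{equation}\label{eq:cross}
\tr\big[(M_1\dd HM_2)(M_3\dd HM_4)^*\big]=\tr\big[M_3^*M_1(\cS+\cT)[M_2M_4^*]\big]\dd t .
\end{equation}
The $\cT$-part of the right side is at most $N^{-1}\|M_3^*M_1\|_2\|M_2M_4^*\|_2\dd t$. Hence $Q_{ij}$ has drift
\[
\big(Q_{i1}Q_{2j}+Q_{i2}Q_{1j}+O(\mathfrak e\tau^{-2})\big)\dd t
\]
and quadratic variation $O(N^{-2}\tau^{-5})\dd t$. The quadratic terms come from $\cS$. Together with the derivative of the prefactor $\tau$, they contribute to the drifts of $s$, $r$ and $\zeta$, per unit of $u$, exactly
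\begin{equation}\label{eq:ric}
-s+s^2-|\zeta|^2,\qquad-r+r^2-|\zeta|^2,\qquad(s+r-1)\zeta .
\end{equation}
As $s=1-\eps+O(\mathfrak e)$, this gives the equations for $r$ and $\zeta$.

Let $\bar s:=\frac12(s_{zz}+s_{ww})=1+O(\mathfrak e)$. By \eqref{eq:rel} and \eqref{eq:ric}, the same terms contribute to the drift of $\eps$
\[
-\eps+\eps(2\bar s-\eps)+\tfrac14(s_{zz}-s_{ww})^2+|\zeta|^2=\eps-\eps^2+|\zeta|^2+O(\eps\mathfrak e+\mathfrak e^2).
\]
Every remaining term of $\dd\eps$ contains a factor $D:=G_z-G_w$, and $\|D\|_2=2\sqrt{\eps/\tau}$. Indeed, the terms $\mathcal R_z,\mathcal R_w$ give $O(\tau\|D\|_2\,\mathfrak e\tau^{-3/2})\dd t=O(\sqrt\eps\,\mathfrak e)\dd u$. For the $\cT$-part of the It\^o correction, write
\[
G_z\,\dd H\,G_z-G_w\,\dd H\,G_w=D\,\dd H\,G_z+G_w\,\dd H\,D .
\]
By \eqref{eq:cross} this part is $O(\tau N^{-1}\|D\|_2\tau^{-5/2})\dd t=O(\sqrt\eps/k)\dd u$. Finally, the martingale part has quadratic variation $O(\tau^2N^{-2}\tau^{-4}\|D\|_2^2)\dd t=O(\eps k^{-2})\dd u$.
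\end{proof}

Without error terms, the equations for $Q_{ij}$ read $\partial_tP=P^2$ for $P=\left(\begin{smallmatrix}Q_{12}&Q_{11}\\Q_{22}&Q_{21}\end{smallmatrix}\right)$. For the Gaussian flow at $t=0$ we have $J_z=\widetilde J_z=\rho_z$ and $F_z=-z$. The solution $P_0(1-tP_0)^{-1}$ with this initial value is
\[
Q_{11}^\circ=Q_{22}^\circ=\kappa_t(z,w),\qquad Q_{12}^\circ=\frac{z\bar w+t(1-|z|^2-|w|^2)}\Delta,
\]
since $\det(1-tP_0)=\Delta$. Define $s^\circ,r^\circ,\zeta^\circ$ from $Q^\circ$ by \eqref{eq:vars}, and put $\eps^\circ:=1-s^\circ$. By \eqref{eq:ric}, the triple $(r^\circ,\zeta^\circ,\eps^\circ)$ solves the equations of Lemma~\ref{lem:sde} with the error and martingale terms removed. With $d:=|z-w|$ and $d':=|\rho_z-\rho_w|\lesssim d$, a direct computation gives
\[
r^\circ=\frac\tau\Delta\Big(\frac{d'^2-d^2}2+\tau(|z|^2+|w|^2-1)\Big),\quad\zeta^\circ=\frac{\ii\tau\Im(z\bar w)}\Delta,\quad\eps^\circ=\frac1\Delta\Big(td^2+\tau\frac{d^2+d'^2}2\Big).
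\]
Therefore
\begin{equation}\label{eq:det}
|r^\circ|\lesssim\tau,\qquad\eps^\circ\asymp\frac{d^2}{\tau+d^2},\qquad|\zeta^\circ|\lesssim\sqrt{\tau\eps^\circ}.
\end{equation}

Write $\tilde r:=r-r^\circ$, and define $\tilde\zeta$ and $\tilde\eps$ in the same way. We measure the errors against the thresholds
\[
\omega:=k^{-2/3},\qquad\theta:=\omega\big(\omega+\sqrt{\eps^\circ}\big)\lesssim\omega,
\]
by setting
\[
\mathbf V:=\Big(k^{5/6}h_z,\ k^{5/6}h_w,\ \frac{\tilde r_{zz}}\omega,\ \frac{\tilde r_{ww}}\omega,\ \frac{\tilde r}\omega,\ \frac{\tilde\zeta}\omega,\ \frac{\tilde\eps}\theta\Big),\qquad\cV:=|\mathbf V|^2 .
\]
For a small constant $c_0\in(0,1)$ let
\[
\sigma=\sigma(z,w):=\inf\{u\in[u_{\rm in},\log N]:\cV_u\ge c_0^2\},\qquad\inf\emptyset:=\infty .
\]

\begin{lem}\label{lem:contract}
There are constants $c_0,C_1>0$ such that the following holds for all deterministic $u_{\rm in}\le v\le v'\le\log N$. On the event $\{\sigma>v\}$, with conditional probability at least $1-C\exp(-ck_{v'}^{1/6})$ given $\cF_v$,
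\[
\cV_u\le C_1\big(e^{-(u-v)/4}\cV_v+k_u^{-1/12}\big)\qquad\text{for all }u\in[v,v'\wedge\sigma].
\]
\end{lem}

\begin{proof}
In this proof the implicit constants do not depend on $c_0$. Before time $\sigma$ we have $g_z,g_w\le2$, $\mathfrak e\lesssim k^{-1/6}\omega$, and $\eps\le\eps^\circ+\theta\le(\theta/\omega)^2$. Using \eqref{eq:det} we get
\begin{align*}
|r|+|r^\circ|&\lesssim\tau+c_0,&\sqrt\eps\,\mathfrak e+\mathfrak e^2&\lesssim k^{-1/6}\theta,\\
\big||\zeta|^2-|\zeta^\circ|^2\big|&\lesssim(\sqrt\tau+c_0)\theta|\mathbf V|,&|(\tilde r-\tilde\eps)\zeta^\circ|&\lesssim\sqrt\tau\,\omega|\mathbf V| .
\end{align*}
Now subtract the deterministic equations from those of Lemma~\ref{lem:sde}. Each component $V$ of $\mathbf V$ then satisfies
\[
\dd V=\Big(-\gamma V+O\big((\sqrt\tau+c_0)|\mathbf V|+k^{-1/6}\big)\Big)\dd u+\dd\cN,
\]
where $\cN$ has quadratic variation $O(k^{-1/3})\dd u$. For the components built from $h$, $r$, $\zeta$ and $\eps$, the rate $\gamma$ is, respectively,
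\[
\frac56,\qquad\frac53,\qquad\frac23+\eps,\qquad\frac{\partial_u\theta}\theta-1+\eps+\eps^\circ .
\]
To bound the last rate, note that $\partial_u\eps^\circ\ge\eps^\circ(1-\eps^\circ)$. The two summands $\omega^2$ and $\omega\sqrt{\eps^\circ}$ of $\theta$ thus have logarithmic derivatives $\frac43$ and at least $\frac76-\frac12\eps^\circ$. (The second summand vanishes identically if $z=w$.) Hence $\gamma\ge\frac16$ in all cases.

If $c_0$ is small enough, It\^o's formula now gives, before time $\sigma$,
\[
\dd\cV\le\Big(\big(-\tfrac14+C\sqrt\tau\big)\cV+Ck^{-1/6}\Big)\dd u+\dd\cN,\qquad\dd[\cN]\lesssim k^{-1/3}\dd u .
\]
Since $\int\sqrt\tau\,\dd u\le2$, the deterministic integrating factor $I_u:=\exp\int_v^u(\frac14-C\sqrt\tau)$ satisfies $I_u\asymp e^{(u-v)/4}$. Therefore
\[
I_u\cV_u\le\cV_v+CI_uk_u^{-1/6}+\int_v^uI\,\dd\cN .
\]
The stopped stochastic integral has quadratic variation $O(I_u^2k_u^{-1/3})$ up to time $u$. Split $[v,v']$ into intervals of length at most one, with right endpoints $v',v'-1,\dots$. By the exponential martingale inequality, the probability that the integral exceeds $I_uk_u^{-1/12}$ somewhere in the interval ending at $v'-j$ is at most $\exp(-c(e^jk_{v'})^{1/6})$. Summing over $j\ge0$ completes the proof.
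\end{proof}

From now on $c_0$ is fixed as in this lemma.

\begin{lem}\label{lem:init}
For both flows, $\cV\le N^{-1/20}$ at time $t_0$ w.o.p., uniformly in $(z,w)$. Moreover, w.o.p.\ $\sigma>\frac12\log N$.
\end{lem}

\begin{proof}
For the Gaussian flow $\cV=0$ at $t=0$. By Lemma~\ref{lem:contract} and continuity, w.o.p.\ $\sigma>\frac12\log N$ and $\cV\le C_1(NT)^{-1/12}$ at time $t_0$.

We compare the two flows at time $t_0$ by Lemma~\ref{lem:meso}(i) of the appendix. It applies to $g_z$, $g_w$ and the $Q_{ij}$. For $z\ne w$ it also applies to $\eps/d^2$, because $G_z-G_w=G_zMG_w$ with $M$ deterministic and $\|M\|\lesssim d$. Since $\theta\gtrsim\omega d$, the two vectors $\mathbf V$ differ by $O(N^{5/6-9/10})$ w.o.p. This proves the first claim for the flow \eqref{eq:flow}. The second claim then follows from Lemma~\ref{lem:contract}.
\end{proof}

Next we pass from the characteristic to the random scale $\hat\eta$.

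\begin{lem}\label{lem:hat}
There is a constant $K_0$ such that, before time $\sigma(z,w)$ and for $k\ge K_0$,
\[
\tfrac12\le\frac{\hat\eta_t(z)}{\rho_z\tau}\le2,\qquad|U_t(z)-\Lambda_t(z,\rho_z\tau)|\lesssim k^{-2/3},\qquad\tau\big|\Re\tr\hat F_z\hat F_w^*-\kappa_t(z,w)\big|\lesssim k^{-2/3}+\tau .
\]
\end{lem}

\begin{proof}
By \eqref{eq:vars} and \eqref{eq:rel}, we have $\tau Q_{ij}=\tau Q^\circ_{ij}+O(\omega)$ for each of the pairs $(z,w)$, $(z,z)$ and $(w,w)$. In particular $\tau\tr J_z^2=\tau\kappa_t(z,z)+O(\omega)\gtrsim1$.

Parametrize $\eta^2=(1+\alpha)\rho_z^2\tau^2$ and let $f(\alpha):=\tau\tr R+\tau/(N\eta^2)-1$. Then
\[
f(0)=h_z/\rho_z+(\rho_z^2k)^{-1}=O(k^{-5/6}),\qquad -f'(\alpha)\gtrsim\tau\tr J_z^2\gtrsim1\quad\text{for }|\alpha|\le\tfrac12 .
\]
So the zero $\hat\alpha$ of $f$, which corresponds to $\hat\eta$, is $O(k^{-5/6})$. This gives the first claim.

The function $\Lambda$ is concave in $\alpha$, with derivative $\frac12k\rho_z^2f$. Hence
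\[
0\le U_t(z)-\Lambda_t(z,\rho_z\tau)\le k|f(0)\hat\alpha|\lesssim k^{-2/3}.
\]
Finally, the resolvent identity gives $\|\hat F_z-F_z\|_2\lesssim|\hat\alpha|\,\|F_z\|_2$, and the same holds at $w$. The last claim follows since $\tau\Re Q_{12}^\circ=\tau\kappa_t+r^\circ$.
\end{proof}

\subsection{The local law under Gibbs weights}

For $z,w\in\cZ$ put $\sigma_{zw}:=\min\{\sigma(z,w),\sigma(z,\bar w),\sigma(z,\bar z)\}$.

\begin{lem}\label{lem:gibbs}
Let $(\pi_{zw})_{z,w\in\cZ}$ be deterministic positive smooth functions on $\mathbb R^{\cZ}$ such that
\begin{equation}\label{eq:weights}
\sum_{z,w}\pi_{zw}=1,\qquad\|\nabla\pi_{zw}\|_1+\|\nabla^2\pi_{zw}\|_1\lesssim\pi_{zw}.
\end{equation}
Then for all $u\in[u_{\rm in},\log N]$,
\[
\E\sum_{z,w}\pi_{zw}(U_u)\one\{\sigma_{zw}\le u\}\lesssim k_u^{-1}.
\]
\end{lem}

\begin{proof}
The function $\pi_{zw}^2$ also satisfies the derivative bound in \eqref{eq:weights}. By the deterministic bounds of Lemma~\ref{lem:U}, the drift of $\pi_{zw}(U)^2$ is at most $C\pi_{zw}(U)^2\dd u$. Hence, for $v\le u$,
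\begin{equation}\label{eq:growth}
\E\big[\pi_{zw}(U_u)^2\,\big|\,\cF_v\big]\le e^{C(u-v)}\pi_{zw}(U_v)^2\le k_v^C\,\pi_{zw}(U_v)^2 .
\end{equation}

Let $\sigma$ be one of the three stopping times in $\sigma_{zw}$. Fix a constant $L>0$ with $C_1e^{-L/4}\le\frac12$, and let $u_{\rm in}\le v\le u-L-1$. On the event $\{v+L\le\sigma\le v+L+1\}$ we have $\cV_v\le c_0^2=\cV_\sigma$. If $k_v$ exceeds a large constant, this is incompatible with the estimate of Lemma~\ref{lem:contract}. Thus
\[
\PP\big(v+L\le\sigma\le v+L+1\,\big|\,\cF_v\big)\le C\exp(-ck_v^{1/6}).
\]
For bounded $k_v$ this inequality is trivial. We combine it with \eqref{eq:growth} by the conditional Schwarz inequality, and then use $\sum_{z,w}\pi_{zw}(U_v)=1$. The result is
\[
\E\sum_{z,w}\pi_{zw}(U_u)\one\{v+L\le\sigma_{zw}\le v+L+1\}\le Ck_v^C\exp(-ck_v^{1/6})\lesssim k_v^{-1}.
\]
Summing over $v=u-L-1,\ u-L-2,\dots$ with $v\ge u_{\rm in}$ gives $O(k_u^{-1})$. What is left is contained in the event that $\sigma_{zw}\le u_{\rm in}+L+1$ for some pair. By Lemma~\ref{lem:init} and a union bound, this event has probability at most $N^{-1}$.
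\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The bound \eqref{eq:propa} is trivial for $K<K_0$. For $K\ge K_0$ it follows from Lemma~\ref{lem:hat} and Lemma~\ref{lem:gibbs}, with $\pi_{zw}=p_zp_w$.

For \eqref{eq:propb}, fix a smooth $\psi:\mathbb R\to[0,1]$ which vanishes on $[-1,1]$ and equals one outside $(-2,2)$. For $0\le t\le t_K$ let
\[
\phi_t(\bx):=\E\,\psi\Big(\frac{\cM_\lambda(\bx+\Gamma_{t_K}-\Gamma_t)-m}y\Big),\qquad\pi^t_{zw}(\bx):=\frac12\E\big[(p_z\delta_{zw}+p_zp_w)(\bx+\Gamma_{t_K}-\Gamma_t)\big].
\]
The weights $\pi^t$ satisfy \eqref{eq:weights} uniformly in $t$. Moreover,
\begin{equation}\label{eq:phider}
|\partial_z\phi_t|\lesssim\frac1y\sum_w\pi^t_{zw},\qquad|\partial_z\partial_w\phi_t|\lesssim\frac{\pi^t_{zw}}y,\qquad\|\nabla^j\phi_t\|_1\lesssim\frac1y\quad(1\le j\le4).
\end{equation}

The function $\phi$ solves the backward Kolmogorov equation of $\Gamma$. So the drift of $\phi_t(U_t)$ involves only the differences between the coefficients in Lemma~\ref{lem:U} and those in \eqref{eq:Gamma}. The difference of the drifts at $z$ and the difference of the covariation rates at $(z,w)$ are both at most
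\[
\frac C\tau\big(k^{-2/3}+\tau+\one\{\sigma_{zw}\le u\}\big).
\]
Indeed, when $u<\sigma_{zw}$ and $k\ge K_0$ this follows from Lemma~\ref{lem:hat}, which also gives $e_t(z)\lesssim(k\tau)^{-1}$. In the other cases we use that all coefficients are $O(1/\tau)$.

We now apply \eqref{eq:phider}, and Lemma~\ref{lem:gibbs} at each fixed time with the weights $\pi^t$. For either flow and any two of its times $t'\le t''\le t_K$, this yields
\begin{equation}\label{eq:interp}
\big|\E\phi_{t''}(U_{t''})-\E\phi_{t'}(U_{t'})\big|\lesssim\frac1y\int_{1/N}^1\big((N\tau)^{-2/3}+\tau\big)\frac{\dd\tau}\tau\lesssim\frac1y .
\end{equation}

Let $U$ refer to the flow \eqref{eq:flow} and $U^{\rm G}$ to the Gaussian flow. By Lemmas~\ref{lem:init} and \ref{lem:hat}, at time $t_0$ each of these fields is w.o.p.\ within $O(1)$ of its own $\Lambda_{t_0}(z,\rho_zT)$, uniformly on $\cZ$. Lemma~\ref{lem:meso}(ii) and \eqref{eq:phider} then give
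\begin{equation}\label{eq:switch}
\big|\E\phi_{t_0}(U_{t_0})-\E\phi_{t_0}(U^{\rm G}_{t_0})\big|\lesssim y^{-1}+N^{-1}.
\end{equation}
At $t=0$ we have $\Lambda_0(z,\rho_z)=\log\rho_z$, so $U_0^{\rm G}=O(1)$ by Lemma~\ref{lem:hat}.

Use \eqref{eq:interp} for $U$ on $[t_0,t_K]$, then \eqref{eq:switch}, and then \eqref{eq:interp} for $U^{\rm G}$ on $[0,t_0]$. We obtain
\[
\E\phi_{t_K}(U_{t_K})=\phi_0(0)+O(y^{-1}+N^{-1}).
\]
By the choice of $\psi$ this implies \eqref{eq:propb}.
\end{proof}

\appendix

\section{Comparison of entry distributions}

In the next lemma, functions of an i.i.d.\ matrix $Y$ are built from the resolvents $G_z$ of the Hermitization of $\sqrt{t_0}\,Y-z$ at $\eta=\rho_zT$.

\begin{lem}\label{lem:meso}
Let $W$ be an i.i.d.\ matrix, independent of $\Xi$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item Let $q$ be the normalized trace of a product of at most four matrices $G_z$ or $G_z^*$, at possibly different points, separated by deterministic matrices of norm $O(1)$. Then $|q(W)-q(\Xi)|\le N^{-9/10}$ w.o.p.
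\item Let $|\cZ|\le N^2$, and let $\phi$ be a smooth function on $\mathbb R^{\cZ}$ with $\|\nabla^j\phi\|_1\le L$ for $1\le j\le4$. Put $f(Y):=\phi\big((\Psi_{\sqrt{t_0}Y}(z,\rho_zT))_{z\in\cZ}\big)$. Then $|\E f(W)-\E f(\Xi)|\lesssim L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W^\alpha:=\sqrt\alpha\,W+\sqrt{1-\alpha}\,\Xi$, which is again an i.i.d.\ matrix. For a smooth function $f$ we differentiate $\E f(W^\alpha)$ in $\alpha$, integrate by parts in $\Xi_{ab}$, and Taylor expand in $W_{ab}$. The second order terms cancel, and we get
\begin{equation}\label{eq:cum}
\Big|\frac{\dd}{\dd\alpha}\E f(W^\alpha)\Big|\lesssim N^{-3/2}\max\E\Big|\sum_{a,b}\partial_{ab}^3f\Big|+\sum_{a,b}\E\Big[\big(|W_{ab}|^4+N^{-2}\big)\sup|\partial^4_{ab}f|\Big].
\end{equation}
Here $\partial_{ab}^j$ is a derivative of order $j$ in the entry $(a,b)$ and its conjugate. The maximum is over the finitely many types of such derivatives. The supremum is over these types and over the matrices obtained by replacing $W_{ab}$ with $\vartheta W_{ab}$, $0\le\vartheta\le1$.

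A derivative $\partial^j_{ab}$ of $\Psi$ or of $Nq$ is a sum of boundedly many products of $j$ entries of matrices $M_1,\dots,M_j$. These matrices do not depend on $(a,b)$, and each of the indices $a$ and $\hat b:=b+N$ occurs $j$ times. For $\Psi$ the $M_i$ are resolvents. For $Nq$ we have $\prod_i\|M_i\|\lesssim T^{-4-j}$.

By the chain rule, the third order term in \eqref{eq:cum} consists of products of three such entries. Either all three entries have one index $a$ and one index $\hat b$, or, up to order and transposition, the product is $(M_1)_{aa}(M_2)_{a\hat b}(M_3)_{\hat b\hat b}$. In both cases the Schwarz inequality bounds the sum over $a,b$ by
\begin{equation}\label{eq:three}
CN\|M_1\|\|M_2\|\|M_3\| .
\end{equation}

For (ii), the first term in \eqref{eq:cum} is therefore $O(LN^{-1/2}T^{-3})$. By \eqref{eq:ll} and rescaling, w.o.p.\ all entries of all $G_z$, $z\in\cZ$, are $O(1)$. This remains true inside the supremum, since there the resolvent changes by $O(T^{-2}|W_{ab}|)$ in norm. So $\sup|\partial_{ab}^4f|$ is $O(L)$ w.o.p., and it is always $O(LT^{-4})$. The second term in \eqref{eq:cum} is thus $O(L)$, which proves (ii).

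For (i), let $V$ be the real or imaginary part of $NT^{10}(q-\E q(\Xi))$. Take $f=(1+V^2)^p$ for a fixed integer $p$, and let constants depend on $p$. We have $|\partial_{ab}^jV|\lesssim1$ for $1\le j\le4$. By \eqref{eq:three}, the first term in \eqref{eq:cum} is $O(\E f)$.

Let $f_{ab}$ be the value of $f$ with $W_{ab}$ replaced by zero. It is independent of $W_{ab}$, and $\sup|\partial_{ab}^4f|\lesssim(1+|W_{ab}|)^{2p}f_{ab}$. Also $f_{ab}\lesssim f$ when $|W_{ab}|\le1$, so $\E f_{ab}\lesssim\E f$. Hence the second term in \eqref{eq:cum} is $O(\E f)$ as well, and Gr\"onwall's inequality gives $\E f(W)\lesssim\E f(\Xi)$.

Finally, $Nq$ is an $O(T^{-5})$-Lipschitz function of the standard Gaussian matrix $\sqrt N\,\Xi$. Gaussian concentration gives $\E f(\Xi)\lesssim1$. As $p$ is arbitrary, both $q(W)$ and $q(\Xi)$ are w.o.p.\ within $N^{-1+11\xi}$ of $\E q(\Xi)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:four}]
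We use the four moment method \cite{TV}, applied to a softmax as in \cite{LLM,CLmax}. In law, $\widetilde X=\sqrt{1-T'}\,W+\sqrt{T'}\,\Xi$, where $T':=1-t_0/t_K\in(0,T]$. Put
\[
\gamma:=\big((1-T')^{-3/2}-(1-T')\big)/T'\in[2,3].
\]
Let $S$ be independent of $\chi$, equal to $1$ with probability $1-T'$, to $\gamma$ with probability $T'/\gamma^2$, and to $0$ otherwise. Then $\E S^2=1$, $\E S^3=(1-T')^{-3/2}$ and $\E S^4=1+O(T)$. Let $W$ have entries distributed as $N^{-1/2}S\chi$. The mixed moments of the entries of $X$ and $\widetilde X$ then agree up to order three, and differ by $O(TN^{-2})$ at order four.

Let $\psi:\mathbb R\to[0,1]$ be smooth, with $\psi=0$ on $(-\infty,\frac13]$ and $\psi=1$ on $[1,\infty)$. Put $f(Y):=\psi(\cM_{N^\delta}(\ell_Y)-m)$, with the softmax taken over $\cG_\Omega$. Since $0\le\cM_{N^\delta}-\max\le\frac13$, it suffices to show that $\E f(X)-\E f(\widetilde X)=o(1)$.

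We replace the entries one at a time. For each intermediate matrix, \eqref{eq:ll} holds at $\eta':=N^{-1+\delta}$. We have $|\partial_\eta G_{ij}|\le\eta^{-1}\max_l\Im G_{ll}$, and $\eta\Im G_{ll}$ increases with $\eta$. Integrating down from $\eta'$, we find that w.o.p.\ $\max_{i,j}|G_{ij}|\lesssim N^{2\delta}$ at $\eta_1$ and $\eta_2$, for all $z\in\cG_\Omega$. By the resolvent identity this bound persists when one entry is changed by $O(N^{-1/4})$.

So w.o.p.\ the first five derivatives of $f$ in the entry being replaced are $O(N^{20\delta})$, uniformly over values of that entry of modulus at most $N^{-1/4}$. They are always $O(N^{10})$. A Taylor expansion around zero shows that each replacement changes $\E f$ by $O(N^{20\delta}(TN^{-2}+N^{-5/2}))$. The total change is $O(N^{-\xi/2})$.
\end{proof}

\section{The Gaussian field}

We use two results of Ding, Roy and Zeitouni \cite[Proposition 1.1 and Theorem 1.2]{DRZ}. Let $n\ge3$, and let $\varphi$ be a centered Gaussian field on an $n\times n$ box with covariance $\log n-\log_+|v-v'|+O(1)$. The first result is \eqref{eq:bn}. The second implies that for every subset $\mathcal A$ of the box and every $y\in\mathbb Z$,
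\begin{equation}\label{eq:drz}
\PP\big(\max_{\mathcal A}\varphi\ge b_n-y\big)\lesssim\big(|\mathcal A|/n^2\big)^{1/2}q_y,\qquad q_y:=(1+|y|)e^{2y}.
\end{equation}
Such fields exist for every $n$: one may take the covariance $\frac12\int_1^{n^2}(s+|v-v'|^2)^{-1}\dd s$.

We also use Kahane's inequality \cite{Kah}. For $0<\alpha<1$ and a centered Gaussian vector $(\varphi_v)$, it states that $\E(\sum_ve^{\varphi_v-\E\varphi_v^2/2})^\alpha$ does not increase when the covariance is increased entrywise.

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
In this proof constants may depend on $K$, and $\|\cdot\|_\mu$ is the $\ell^\mu$ norm of a vector, with $\mu:=\lambda/\sqrt2>4$. We first show that, for $\varphi$ as above,
\begin{equation}\label{eq:norm}
\E\|e^\varphi\|_\mu\lesssim e^{b_n}.
\end{equation}
Let $n_y$ be the number of points where $\varphi\ge b_n-y$. Given $M\ge1$, let $\mathcal A$ contain each point independently with probability $1/M$. If $n_y\ge M$, then $\mathcal A$ contains one of these points with conditional probability at least $1-e^{-1}$. So \eqref{eq:drz} gives $\PP(n_y\ge M)\lesssim M^{-1/2}q_y$, and hence $\E n_y^{1/\mu}\lesssim\min\{q_y,q_y^{2/\mu}\}$. Now \eqref{eq:norm} follows from $\|e^{\varphi-b_n}\|_\mu\le\sum_{y\in\mathbb Z}e^{1-y}n_y^{1/\mu}$ and $\mu>4$.

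Next let $d=|z-w|$. By \eqref{eq:kappa}, we have $\kappa_t=(2\tau)^{-1}+O(1+d^2/\tau^2)$ for $\tau\ge d^2$, and $\kappa_t\lesssim d^{-2}$ otherwise. Therefore
\[
\mathcal C(z,w):=\int_0^{t_K}\kappa_t(z,w)\dd t=-\log\big(|z-w|+N^{-1/2}\big)+O_K(1).
\]
By \eqref{eq:Gamma},
\[
\sqrt2\,\Gamma_{t_K}(z)=\Theta(z)-\frac{\one_{\beta=1}}{\sqrt2}\mathcal C(z,\bar z),
\]
where $\Theta$ is a centered Gaussian field with covariance $\mathcal C(z,w)+\one_{\beta=1}\mathcal C(z,\bar w)$. Let $n:=\lceil100\sqrt N\rceil$, so that $b_n=\sqrt2\,m_N+O(1)$.

For the lower bound, restrict to a fixed square in the interior of $\Omega$, at positive distance from the real axis. There $\mathcal C(z,\bar w)=O(1)$, so \eqref{eq:bn} applies to $\Theta$. This suffices because $\cM_\lambda\ge\max$.

For the upper bound, note that $e^{\sqrt2\cM_\lambda(\Gamma)}=\|e^{\sqrt2\Gamma}\|_\mu$. By Markov's inequality it is enough to prove
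\begin{equation}\label{eq:goal}
\E\|e^{\sqrt2\Gamma_{t_K}}\|_\mu\lesssim e^{b_n}.
\end{equation}
Suppose that on a subset of a lattice box of side $n'=ne^{-l}\ge3$, with $l\ge0$, the covariance of $\Theta$ in lattice coordinates is
\begin{equation}\label{eq:box}
2l+\log n'-\log_+|v-v'|+O(1).
\end{equation}
Let $\mathfrak g$ be an independent standard Gaussian, and let $\varphi$ be a field as above on this box. For large $C$, the covariance of $\Theta+C\mathfrak g$ dominates that of $\varphi+\sqrt{2l}\,\mathfrak g$ entrywise, and their variances differ by $O(1)$. Kahane's inequality and \eqref{eq:norm} give, on this subset,
\begin{equation}\label{eq:onebox}
\E\|e^\Theta\|_\mu\lesssim e^{l+b_{n'}}\lesssim(1+l)^{3/4}e^{-l}e^{b_n}.
\end{equation}
For $\beta=2$ a single box with $l=0$ proves \eqref{eq:goal}.

For $\beta=1$, split $\cZ$ into the strips $2^j\le\pm\Im z<2^{j+1}$, $j\ge2$, and the strip $|\Im z|<4$, all in lattice units. Let $n'=2^j$ for the former and $n'=8$ for the latter. Each strip is covered by $O(e^l)$ boxes of side $n'=ne^{-l}$. In each box $\mathcal C(z,\bar w)=l+O(1)$. So \eqref{eq:box} holds there, and the mean of $\sqrt2\,\Gamma_{t_K}$ is $-l/\sqrt2+O(1)$. By \eqref{eq:onebox} and the triangle inequality, the strip contributes $O((1+l)^{3/4}e^{-l/\sqrt2}e^{b_n})$ to \eqref{eq:goal}. The sum over the strips is $O(e^{b_n})$.
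\end{proof}

\section{Determinant inequalities}

Let $A$ be deterministic with singular values $a_i$. Let $Y$ have independent centered entries of variance $\mathsf v$. Distinct multilinear monomials in the entries of $Y$ are orthogonal, so the Cauchy--Binet formula gives
\begin{equation}\label{eq:second}
\E\det(A+Y)=\det A,\qquad\E|\det(A+Y)|^2=\sum_{j=0}^Nj!\,\mathsf v^j\,\mathrm e_{N-j}(a_1^2,\dots,a_N^2).
\end{equation}
Here $\mathrm e_j$ is the elementary symmetric polynomial of degree $j$.

\begin{proof}[Proof of Lemma~\ref{lem:last}]
The assumptions give $\sum_i\eta^2/(a_i^2+\eta^2)\le4K$. In particular, at most $8K$ singular values are below $\eta$. Let $A'$ have the same singular vectors as $A$, and singular values $a_i':=\max\{a_i,\eta\}$. Since
\[
\frac{a_i^2+\eta^2}{a_i'^2}\le\min\Big\{2,\ 1+\frac{2\eta^2}{a_i^2+\eta^2}\Big\},
\]
we have
\[
\log|\det A'|\ge\tfrac12\log\det(AA^*+\eta^2)-4K,\qquad N^{-2}\sum_i(a_i')^{-2}\le2/K .
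\]
Apply \eqref{eq:second} with $\mathsf v=N^{-2}$, and use $j!\,\mathrm e_j\le\mathrm e_1^j$ for the variables $(a_i')^{-2}$. It follows that $\det(A'+N^{-1/2}\Xi)/\det A'$ has mean one and variance at most $\sum_{j\ge1}(2/K)^j\le4/K$. Thus
\begin{equation}\label{eq:cheb}
\PP\big(|\det(A'+N^{-1/2}\Xi)|\le\tfrac12|\det A'|\big)\le16/K .
\end{equation}

Let $n:=\lceil16K\rceil$. Choose real $N\times n$ isometries $\Pi_1$ and $\Pi_2$ whose ranges contain the real and imaginary parts of the left, respectively right, singular vectors with $a_i<\eta$. Then $A'-A=N^{-1}\Pi_1S\Pi_2^{\mathfrak t}$ for a complex $n\times n$ matrix $S$ with $\|S\|\le2K$.

The matrix $Z:=\sqrt N\,\Pi_1^{\mathfrak t}\Xi\Pi_2$ is a standard Gaussian $n\times n$ matrix, independent of $\sqrt N\,\Xi-\Pi_1Z\Pi_2^{\mathfrak t}$. Conditionally on the latter,
\[
\det(A+N^{-1/2}\Xi)=P(Z),\qquad\det(A'+N^{-1/2}\Xi)=P(Z+S),
\]
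where $P$ is a complex polynomial of degree at most $n$ in $n^2$ variables. The case $P\equiv0$ is contained in the event in \eqref{eq:cheb}. A non-zero polynomial vanishes at $Z$ with probability zero, for real as well as complex $Z$. By compactness of the unit sphere in this finite dimensional space of polynomials,
\[
\lim_{\alpha\to0}\ \sup_{P\ne0,\ \|S\|\le2K}\PP\big(|P(Z)|\le\alpha|P(Z+S)|\big)=0 .
\]
Choose $\alpha=\alpha(K)>0$ so that this supremum is at most $1/K$. The lemma follows with $y=4K+\log(2/\alpha)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $\varrho(z):=e^{\Psi_X(z,0)}$ for $z\in\mathbb C$. For any $z_0$, the entire function
\[
f(w):=\det\big(X-z_0-N^{-1/2}w\big)\exp\big(\tfrac N2(1-|z_0|^2)-\sqrt N\,\bar z_0w\big)
\]
satisfies $|f(w)|=\varrho(z_0+N^{-1/2}w)e^{|w|^2/2}$. The mean value inequality gives $\sup_{|z|\le1}\varrho^2\lesssim N\int_{|z|\le2}\varrho^2$. By \eqref{eq:second}, $\E\varrho(z)^2\le N!\,N^{-N}e^N\lesssim\sqrt N$. Hence $\sup_{|z|\le1}\varrho\le N$ with probability $1-O(N^{-1/2})$, and we work on this event.

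Suppose that $\varrho\le2\varrho(z_0)$ on the disc of radius $N^{-1/2}$ around $z_0$. Then $|f|\le4|f(0)|$ on the unit disc, and the Schwarz lemma gives $|f(w)-f(0)|\le5|w||f(0)|$. Thus $\varrho\ge\frac12\varrho(z_0)$ within distance $(20\sqrt N)^{-1}$ of $z_0$, and in particular at the nearest lattice point.

Now assume that some $z_0\in\Omega$ has $\varrho(z_0)>\max\{1,2\max_{\cG_{\Omega'}}\varrho\}$. By the previous paragraph there is $z_1$ with $|z_1-z_0|\le N^{-1/2}$ and $\varrho(z_1)>2\varrho(z_0)$. We can repeat this step $\lceil2\log N\rceil$ times while staying at distance $\gtrsim1$ from the boundary of $\Omega'$. This produces a point of the unit disc where $\varrho>N$, which is a contradiction.
\end{proof}

\end{document}
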